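\documentclass[12pt,twoside]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,a4wide}
\numberwithin{equation}{section}
\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Proposition}[Theorem]{Proposition}
\newtheorem{Corollary}[Theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{Definition}[Theorem]{Definition}
\newcommand{\PP}{\mathcal P}
\newcommand{\SSS}{\mathcal S}
\newcommand{\EE}{\mathcal E}
\newcommand{\norm}[1]{\lVert #1\rVert}
\newcommand{\abs}[1]{\lvert #1\rvert}
\newcommand{\HS}{\mathrm{HS}}
\renewcommand{\phi}{\varphi}
\DeclareMathOperator{\tr}{tr}

\begin{document}

\title[Generalized Gaussian and free random variables]
{Generalized Gaussian random variables as functions of free ones}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that $n$ $q$-Gaussian random variables are transformed into free
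semicircular ones by an invertible triangular change of variables if $nq^2<1$,
and that no such change exists if $(n-1)q^2>1$. In particular they generate a free
group factor for $\abs q<1/\sqrt n$. In contrast with the free case, the theorems of
Cram\'er and Marcinkiewicz hold in the $q$-Gaussian exchangeability system for $0<\abs q<1$.
\end{abstract}

\maketitle
\tableofcontents

Lehner \cite{L2} examined which characterizations of the normal law remain true for
generalized Gaussian random variables. Those of Cram\'er and Marcinkiewicz do not, and
the counterexamples come from free probability. This raises the question how far the other
generalized Gaussians are from the free ones. For the main examples, the $q$-Gaussians of
Bo\.zejko and Speicher \cite{BS1,BKS}, it becomes the isomorphism problem: do $n$ of them
generate a free group factor?

Guionnet and Shlyakhtenko \cite{GS} showed that they do if $\abs q$ is sufficiently small, and
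Nelson and Zeng \cite{NZ1,NZ2} extended this to small mixed parameters $q_{ij}$. These proofs expand
a kernel in a norm of $\ell^1$ type, in which it cannot converge unless $n\abs q<1$. We know of no
isomorphism theorem outside this perturbative range. Several properties of free group factors are
known for all $q$ \cite{R,Av,MS}, whereas with infinitely many variables the algebras do depend on $q$
\cite{BCKW,C,DY}.

Our main result, Theorem~\ref{thm:main}, is a criterion for one variable $X_0$ of a mixed Gaussian
family. If $\sum_j q_{0j}^2<1$, then $X_0$ can be replaced by a semicircular variable which is free
from the remaining ones, without changing the generated $C^*$-algebra. The parameters among the
remaining variables need not be small. If $\sum_{j\ne0}q_{0j}^2>1$, no such replacement exists.
For constant $q$ this gives the isomorphism for $nq^2<1$, and it determines, up to one variable,
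the largest $n$ for which the isomorphism can be chosen triangular.

The change of variables is the flow of an explicit vector field. Flows were used in free
transport in \cite{DGS,JLS}, and triangular transport is due to Jekel \cite{J}. We need no Lipschitz
estimate for the field, because the flow is constructed as a unitary evolution on Fock space.
Its generator is skew-symmetric, so only the part which raises the degree has to be estimated.
In the last section we return to the theorems of Cram\'er and Marcinkiewicz.

\section{Preliminaries}

Let $I$ be a set of $n$ letters and let $Q=(q_{ij})_{i,j\in I}$ be a real symmetric matrix with
$\abs{q_{ij}}\le q_*$, where $0<q_*<1$. Let $\PP$ be the algebra of noncommutative polynomials in
selfadjoint variables $X_i$, $i\in I$. For a word $w=w_1\cdots w_k$ we write
$X_w=X_{w_1}\cdots X_{w_k}$ and $\bar w=w_k\cdots w_1$.

\begin{Definition}
A \emph{pairing} of a word is a pair partition of its positions which joins only equal letters.
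We draw the pairs as chords of a disc. A crossing of a chord of letter $i$ with a chord of letter $j$
has weight $q_{ij}$, and the \emph{weight} of a pairing is the product over its crossings.
The family $(X_i)$ is \emph{$Q$-Gaussian} if $\phi(X_w)$ is the sum of the weights of all pairings of $w$.
It is \emph{$q$-Gaussian} if all $q_{ij}$ equal $q$.
\end{Definition}

Let $H_k=\ell^2(I^k)$, with the words as orthonormal basis, and put
$$
P_kw=\sum_{\sigma\in\mathfrak S_k}\Bigl(\prod_{a<b,\ \sigma(a)>\sigma(b)}q_{w_{\sigma(a)}w_{\sigma(b)}}\Bigr)
w_{\sigma(1)}\cdots w_{\sigma(k)}.
$$

\begin{Theorem}[\cite{BS2,Kr}]\label{thm:BS}
The operators $P_k$ are positive definite, and $\phi$ is a positive definite trace on $\PP$.
The $X_i$ act boundedly on $L^2(\PP,\phi)$, and $\phi$ is faithful on the von Neumann algebra
which they generate. For every word $w$ there is a polynomial $W(w)=X_w+(\text{terms of lower degree})$,
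which depends only on the letters of $w$ and the parameters among them, such that $W(w)^*=W(\bar w)$
and the \emph{Wick formula} holds: $\phi(W(u_1)\cdots W(u_r))$ is the sum of the weights of those pairings
of $u_1\cdots u_r$ in which no chord has both ends in the same word $u_i$.
\end{Theorem}

We denote the $C^*$-algebra and the von Neumann algebra generated by the $X_i$ by $A_Q$ and $\Gamma_Q$.
Let $F_k$ be the space $H_k$ with the inner product $(f,P_kg)$. The linear extension of $W$ identifies
$\bigoplus F_k$ isometrically with $\PP\subset L^2(\phi)$, and we use this identification freely.
The operator $N$ is multiplication by $k$ on $F_k$. The bilinear form
$$
[f,g]=\phi(W(f)W(g))
$$
identifies $F_k$ isometrically with its dual.

The \emph{type} of a word is the multiset of its letters. Words of different types are orthogonal
in $F_k$, and reversal of words commutes with $P_k$. Hence an operator which is a scalar on each type,
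possibly followed by reversal, has the same norm and the same Hilbert--Schmidt norm on $F_k$ as on $H_k$.

For a word $w$ of length $a+b$ define the coproduct
$$
\Delta_{a,b}w=\sum_{\abs J=a}\Bigl(\prod_{i\notin J,\ j\in J,\ i<j}q_{w_iw_j}\Bigr)\,w_J\otimes w_{J^c},
$$
where $w_J$ is the subword in the positions $J$. We write $\sum w_{(1)}\otimes w_{(2)}$ for the sum over all
$(a,b)$. The coproduct is coassociative and
\begin{equation}\label{eq:PDelta}
P_{a+b}=(P_a\otimes P_b)\Delta_{a,b}.
\end{equation}
On $H_{a+b}$ the norm of $\Delta_{a,b}$ is at most $C_0=\prod_{j\ge1}(1-q_*^j)^{-1}$. This bounds the
spectrum of $(P_a\otimes P_b)^{-1}P_{a+b}$ and gives Bo\.zejko's inequality \cite{B2}
\begin{equation}\label{eq:upper}
P_{a+b}\le C_0\,P_a\otimes P_b .
\end{equation}
Thus concatenation $F_a\otimes F_b\to F_{a+b}$ and its adjoint $\Delta_{a,b}$ have norm at most $C_0^{1/2}$.

In the Wick formula we call the set of chords between $u_i$ and $u_j$ the \emph{band} $ij$.

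\begin{Lemma}\label{lem:bands}
Let $f_1,\dots,f_r$ be homogeneous. The pairings with prescribed band sizes $k_{ij}$ contribute
to $\phi(W(f_1)\cdots W(f_r))$ the number obtained as follows.
Split each $f_i$ by the iterated coproduct into factors of lengths
$k_{i,i-1},k_{i,i-2},\dots,k_{i,i+1}$, the indices being read modulo $r$.
For any two bands with four distinct interlaced ends, multiply by $\prod q_{ab}$, where $a$ runs
through the letters of one band and $b$ through those of the other.
Contract the two factors belonging to each band by $[\cdot,\cdot]$.
\end{Lemma}
\begin{proof}
We may assume that the $f_i$ are words. Two chords which leave $f_i$ in different bands cross exactly when
their order in $f_i$ is opposite to the listed order of the bands. These crossings are counted by the
coproduct. Crossings within a band are counted by $[\cdot,\cdot]$. Chords in bands without a common end
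cross exactly when the bands interlace.
\end{proof}

The first inequality below is due to Bo\.zejko \cite{B2} for constant $q$.

\begin{Corollary}\label{cor:haagerup}
There is a constant $C$, depending only on $q_*$, such that
$$
\norm{W(f)}\le C(k+1)\norm f\qquad(f\in F_k).
$$
For $z=\sum f_\alpha\otimes g_\alpha\in F_k\otimes F_k$ the operator
$x\otimes y\mapsto\sum W(f_\alpha)x\otimes yW(g_\alpha)$ on $L^2(\phi)\otimes L^2(\phi)$ has norm at most
$C(k+1)^2\norm z$.
\end{Corollary}
\begin{proof}
For $r=3$ the degrees determine the band sizes, and no bands interlace. Three tensors contracted
pairwise give the trace of a product of three matrices, and
\begin{equation}\label{eq:triangle}
\abs{\tr(M_1M_2M_3)}\le\norm{M_1}_{\HS}\norm{M_2}_{\HS}\norm{M_3}_{\HS}.
\end{equation}
Therefore each of the $k+1$ parts of $W(f)$, which change the degree by $k,k-2,\dots,-k$, has norm at most
$C_0^{3/2}\norm f$. The same argument, with $\Delta\otimes\Delta$ in place of $\Delta$, applies to the
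$(k+1)^2$ parts of the second operator.
\end{proof}

We shall also need the reverse of \eqref{eq:upper}, with a constant independent of both $a$ and $b$.
For $a=1$ this was proved in \cite{B1}. Iterating that case loses an exponential factor, which we cannot afford.
For a word of length $k$ put
$$
Rw=(-1)^k\Bigl(\prod_{a<b}q_{w_aw_b}\Bigr)\bar w .
$$
For every nonempty word we have the antipode identity
\begin{equation}\label{eq:antipode}
\sum w_{(1)}\,R w_{(2)}=0 .
\end{equation}
Indeed, the terms of the coproduct indexed by $J\not\ni k$ and by $J\cup\{k\}$ give the same word with
opposite coefficients. Identities of this kind underlie the positivity proofs in \cite{Z,BS2}.

\begin{Lemma}\label{lem:lower}
There is a constant $C_1$, depending only on $q_*$, such that
$P_a\otimes P_b\le C_1P_{a+b}$ for all $a$ and $b$.
\end{Lemma}
\begin{proof}
All norms in this proof are taken on the spaces $H_k$. Let $E_c=-RP_c^{-1}$. This is a selfadjoint operator with
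$\norm{E_c}\le q_*^{c(c-1)/2}p_c$, where $p_c=\norm{P_c^{-1}}$. By \eqref{eq:PDelta} and \eqref{eq:antipode},
\begin{equation}\label{eq:recursion}
P_k^{-1}=\sum_{c=1}^kP_{k-c}^{-1}\otimes E_c\qquad(k\ge1).
\end{equation}
For $k\ge2$, moving the term $c=k$ to the left gives
$(1-q_*)p_k\le\sum_{c=1}^{k-1}p_{k-c}p_c$. Since $p_1=1$, comparison with the Catalan numbers yields
$p_k\le(4/(1-q_*))^k$.

Iterating \eqref{eq:recursion} shows that $P_k^{-1}$ is the sum of
$E_{c_1}\otimes\dots\otimes E_{c_r}$ over all compositions of $k$. We sort the compositions of $a+b$ according to the part,
if there is one, which contains both positions $a$ and $a+1$:
$$
P_{a+b}^{-1}=P_a^{-1}\otimes P_b^{-1}+\sum_{i=1}^a\sum_{j=1}^bP_{a-i}^{-1}\otimes E_{i+j}\otimes P_{b-j}^{-1}.
$$
By \eqref{eq:upper} we have $P_{a-i}^{-1}\otimes1\le C_0^iP_a^{-1}$ and $1\otimes P_{b-j}^{-1}\le C_0^jP_b^{-1}$.
Hence $P_{a+b}^{-1}\le C_1P_a^{-1}\otimes P_b^{-1}$ with
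\[
C_1=1+\sum_{c\ge2}(c-1)\Bigl(\frac{4C_0}{1-q_*}\Bigr)^cq_*^{c(c-1)/2}<\infty .\qedhere
\]
\end{proof}

\section{Difference quotients. Deformation of the moments}

Fix a letter $0\in I$ and put
$$
\rho^2=\sum_{j\in I}q_{0j}^2,\qquad \Lambda w=q_{0w_1}\cdots q_{0w_k}\,w .
$$
The Hilbert--Schmidt norm of $\Lambda$ on $F_c$ is $\rho^c$. This operator, and with it the condition
$nq^2<1$, appear in Shlyakhtenko's estimates of the free entropy dimension \cite{Sh}.

The free difference quotient $\partial:\PP\to\PP\otimes\PP$ is given by
$\partial X_w=\sum_{w=a0b}X_a\otimes X_b$. We put $(x\otimes y)\#z=xzy$.
For $f\in F_k$ let $D_pf\in F_p\otimes F_{k-1-p}$ be the coefficient of the letter $0$ in position $p+1$,
and let $D=\sum_pD_p$, so that $Dw=\sum_{w=a0b}a\otimes b$. Two applications of Lemma~\ref{lem:lower} give
\begin{equation}\label{eq:Dp}
\norm{D_pf}\le C_1\norm f .
\end{equation}
For constant $q$, an expansion of $\partial W(w)$ was found by Miyagawa and Speicher \cite{MS}.
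We need it in the following form.

\begin{Lemma}\label{lem:partial}
We have $\partial=TD$, where
$$
T(a\otimes b)=\sum[a_{(2)},\Lambda Rb_{(1)}]\;a_{(1)}\otimes b_{(2)} .
$$
The part $T_c$ of $T$ which removes $c$ letters from each factor satisfies
\begin{equation}\label{eq:Tc}
\norm{T_c}\le C_0\,\rho^cq_*^{c(c-1)/2}.
\end{equation}
\end{Lemma}
\begin{proof}
Adjoin a letter $0'$ with the same parameters as $0$, including $q_{0'0'}=q_{00'}=q_{00}$.
Rotations of the pair $(X_0,X_{0'})$ preserve $\phi$ and the degree. They therefore commute with $W$,
because $W(w)$ is the component of $X_w$ orthogonal to the polynomials of lower degree.
Differentiating at the angle zero we obtain, for words $w$ in the original letters,
$$
\partial W(w)\#X_{0'}=\sum_{w=a0b}W(a0'b).
$$
For words $a,b$ in the original letters, the Wick formula gives
$$
W(a)X_{0'}W(b)=\sum[a_{(2)},\Lambda b_{(1)}]\;W(a_{(1)}0'b_{(2)}),
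$$
since every chord from $a$ to $b$ passes over $0'$. The polynomials $W(a0'b)$ are linearly independent.
Thus $D=T'\partial$, where $T'$ is defined like $T$ but without $R$.

By Lemma~\ref{lem:bands}, $[x,yz]=\sum[x_{(2)},y][x_{(1)},z]$. Together with coassociativity and
\eqref{eq:antipode} this gives
\begin{align*}
TT'(a\otimes b)&=\sum[a_{(3)},\Lambda b_{(1)}][a_{(2)},\Lambda Rb_{(2)}]\;a_{(1)}\otimes b_{(3)}\\
&=\sum[a_{(2)},\Lambda(b_{(1)}Rb_{(2)})]\;a_{(1)}\otimes b_{(3)}=a\otimes b .
\end{align*}
Hence $\partial=TD$. The functional $x\otimes y\mapsto[x,\Lambda Ry]$ on $F_c\otimes F_c$ has norm
$\norm{\Lambda R}_{\HS}\le\rho^cq_*^{c(c-1)/2}$, and the two coproducts contribute the factor $C_0$.
\end{proof}

From now on assume $\rho<1$, and fix $\theta$ with $\sqrt\rho<\theta<1$. For $0\le t\le1$ define $Q(t)$ by
$$
q_{00}(t)=t^2q_{00},\qquad q_{0j}(t)=q_{j0}(t)=tq_{0j}\quad(j\ne0),
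$$
leaving the other entries unchanged. The objects $\phi$, $W$, $F_k$, $\Lambda$ now refer to $Q(t)$, and a dot
denotes the derivative in $t$. The number $\rho$ keeps its value at $t=1$, so \eqref{eq:Tc} holds for all $t$.
The letter $C$ denotes constants which depend only on $n,q_*,\rho,\theta$.

\begin{Proposition}\label{prop:field}
For each $t$ there is a selfadjoint element $v=\sum_mW(v_m)$ of $A_{Q(t)}$, with $v_m\in F_m$ and
$\norm{v_m}\le Cm\rho^{(m-1)/2}$ for $m\ge1$, $v_0=0$, such that the derivation $\delta x=\partial x\#v$ satisfies
\begin{equation}\label{eq:continuity}
\dot\phi(x)=\phi(\delta x)\qquad(x\in\PP).
\end{equation}
For fixed $y\in\PP$ the number $\phi(vy)$ is a polynomial in $t$.
\end{Proposition}
\begin{proof}
The operator $B=N\Lambda/(2t)$ is polynomial in $t$, because $N$ vanishes on $F_0$. Its Hilbert--Schmidt
norm on $F_c$ is at most $c\rho^c$. Put
$$
\beta(a\otimes b)=[a,Bb],\qquad \ell=\beta\circ\partial .
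$$
We first describe $\beta$ on monomials. Let $*$ be a new letter with $q_{*j}=\lambda q_{0j}(t)$.
The Wick formula gives $\phi(X_*xX_*y)=[x,\lambda^N\Lambda y]$ for $x,y\in\PP$. Differentiate at $\lambda=1$.
It follows that $2t\,\beta(X_a\otimes X_b)$ is a sum over the pairings of $0a0b$ in which the two displayed
letters form a chord $e$. Each pairing contributes its weight times the number $\mathrm{cr}(e)$ of chords
crossing $e$. In particular $\ell(y)$ is polynomial in $t$, and $\ell(y^*)=\overline{\ell(y)}$ by reflection of the disc.

The weight of a pairing for $Q(t)$ is its weight for $Q$ times $t^{\sum\mathrm{cr}(e)}$, where the sum runs over
its chords of letter $0$. Each such chord has two ends, and weights are invariant under rotation of the disc. Therefore
\begin{equation}\label{eq:cyclic}
\dot\phi(X_w)=\sum_{w=a0b}\ell(X_bX_a).
\end{equation}

Next let $f\in F_m$. The functional $\beta$ pairs only factors of equal length, and $T$ removes equally many letters
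from both factors. Thus $\ell(W(f))=0$ unless $m=2c+1$, and then only $D_cf$ contributes.
By \eqref{eq:Dp} and \eqref{eq:Tc},
$$
\abs{\ell(W(f))}\le\sum_{j=0}^c(c-j)\rho^{c-j}\,C_0\rho^jq_*^{j(j-1)/2}\,C_1\norm f\le Cc\rho^c\norm f .
$$
So $\ell(W(f))=[v_m,f]$ for a vector $v_m$ with the stated bound. By Corollary~\ref{cor:haagerup} the series
$v=\sum W(v_m)$ converges in norm. We have $\ell(y)=\phi(vy)$ for all $y\in\PP$, whence $v=v^*$.
Since $\phi$ is a trace, \eqref{eq:cyclic} is \eqref{eq:continuity}.
\end{proof}

The next estimate concerns only the part of $\delta$ which does not lower the degree.

\begin{Proposition}\label{prop:raising}
For $f\in F_k$ and $g\in F_l$ with $l\ge k$,
$$
\bigl|\phi\bigl(\delta(W(f))\,W(g)\bigr)\bigr|\le Ck\,\theta^{l-k}\norm f\norm g .
$$
\end{Proposition}
\begin{proof}
By Lemma~\ref{lem:partial}, $\partial W(f)$ is the sum of the tensors $\zeta=T_jD_pf$ over $0\le p<k$ and $j\ge0$.
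They satisfy $\norm\zeta\le Cq_*^{j(j-1)/2}\norm f$. Fix $p$, $j$ and $m$, write $\zeta=\sum a\otimes b$, and apply
Lemma~\ref{lem:bands} to
$$
\sum\phi\bigl(W(a)W(v_m)W(b)W(g)\bigr).
$$
Let $c$ be the size of the band between $a$ and $b$, and $r$ the size of the band between $v_m$ and $g$.
These two are the only interlaced bands. Let $x$ and $y$ be the numbers of chords from $\zeta$ to $v_m$ and to $g$. Then
$$
m=r+x,\qquad l=r+y,\qquad k-1-2j=2c+x+y ,
$$
and consequently
\begin{equation}\label{eq:count}
m\ge r=l-k+1+2c+x+2j .
\end{equation}
In particular $m>l-k$ and $r\ge2c$. There are at most $(m+1)^3$ choices of the band sizes.

Fix such a choice. The four iterated coproducts have norm at most $C_0$ each. To contract the band between $a$ and $b$,
use an orthonormal basis of $F_c$ whose vectors each have a single type, together with its dual basis.
This replaces the split tensor $\zeta$ by a sum of $n^c$ tensors $\zeta_\alpha$ with
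$\sum\norm{\zeta_\alpha}^2\le C\norm\zeta^2$. For fixed $\alpha$, the interlacing factor acts on the band between $v_m$
and $g$ as a scalar on each type, of modulus at most $q_*^{rc}$. What remains is a pairwise contraction of
$\zeta_\alpha$, $v_m$ and $g$. By \eqref{eq:triangle} and the Cauchy--Schwarz inequality, the contribution is at most
$$
Cn^{c/2}q_*^{rc}\norm\zeta\norm{v_m}\norm g .
$$
Since $r\ge2c$, the factor $n^{c/2}q_*^{rc}\le n^{c/2}q_*^{2c^2}$ is bounded. Summing over the band sizes and over
$j$, $p$, $m$ we obtain
\[
Ck\norm f\norm g\sum_{m>l-k}(m+1)^3\norm{v_m}\le Ck\,\theta^{l-k}\norm f\norm g.\qedhere
\]
\end{proof}

\section{Changes of variables. The theorem of Guionnet and Shlyakhtenko}

For constant $q$ we write $A_q(n)$ and $\Gamma_q(n)$. At $q=0$ the variables are free and semicircular,
and $\Gamma_0(n)$ is the von Neumann algebra $L(\mathbb F_n)$ of the free group \cite{VDN}.

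\begin{Theorem}[\cite{GS}]
For every $n$ there is $q_0(n)>0$ such that $A_q(n)\cong A_0(n)$ and $\Gamma_q(n)\cong L(\mathbb F_n)$
whenever $\abs q<q_0(n)$.
\end{Theorem}

We prove the following stronger statement.

\begin{Theorem}\label{thm:main}
Let $(X_i)_{i\in I}$ be a finite $Q$-Gaussian family with all $\abs{q_{ij}}<1$, and let $0\in I$.
\begin{enumerate}
\item[(i)] If $\sum_{j\in I}q_{0j}^2<1$, there is a standard semicircular variable $S\in A_Q$ which is free from
$\{X_j:j\ne0\}$ and which, together with these variables, generates $A_Q$ as a $C^*$-algebra.
\item[(ii)] If $\sum_{j\ne0}q_{0j}^2>1$, then $\Gamma_Q$ is not generated by $\{X_j:j\ne0\}$ together with
a $*$-subalgebra free from these variables.
\end{enumerate}
\end{Theorem}

When $q_{00}=0$, the two parts leave open only the case of equality. For the proof we need an instance of the
commutator method for evolution equations (cf.\ \cite{Ka}).
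Let $\mathcal H=\bigoplus_{k\ge0}\mathcal H_k$ be a real Hilbert space with finite dimensional summands and degree
operator $N$. Let $\SSS$ be the Fr\'echet space of vectors for which all the norms
$\norm\xi_{(p)}=\norm{(1+N)^p\xi}$ are finite.

\begin{Lemma}\label{lem:evolution}
Let $K(t)$, $0\le t\le1$, be skew-symmetric matrices whose blocks $K^{lk}(t):\mathcal H_k\to\mathcal H_l$ are
continuous in $t$ and satisfy
$$
\norm{K^{lk}(t)}\le C(1+\min(k,l))\,\theta^{\abs{k-l}} .
$$
Then the equation $\dot\xi=K\xi$ has a unique $C^1$ solution in $\SSS$ for every initial time and every initial value in
$\SSS$. The map $\xi(1)\mapsto\xi(0)$ is an isometric bijection of $\SSS$.
\end{Lemma}
\begin{proof}
Schur's test gives $\norm{K\xi}_{(p)}\le C_p\norm\xi_{(p+1)}$, and $t\mapsto K(t)\xi$ is continuous in $\SSS$.
By skew-symmetry solutions have constant norm, so they are unique.

Let $\Pi_M$ be the projection onto the degrees at most $M$, and let $\xi^M$ solve $\dot\xi=\Pi_MK\Pi_M\xi$ with
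truncated initial value. Skew-symmetry gives
$$
\frac d{dt}\norm{\xi^M}_{(p)}^2=\sum_{k,l}\bigl((1+l)^{2p}-(1+k)^{2p}\bigr)\langle\xi^M_l,K^{lk}\xi^M_k\rangle .
$$
For $l>k$ and $p\ge1$,
$$
\bigl((1+l)^{2p}-(1+k)^{2p}\bigr)(1+k)\le2p\,(1+l-k)^p(1+l)^p(1+k)^p .
$$
By Schur's test the derivative is therefore at most $C_p\norm{\xi^M}_{(p)}^2$ in modulus. Thus $\xi^M(t)$ is bounded in $\SSS$,
uniformly in $M$ and $t$. It follows that
$$
\norm{\dot\xi^M-K\xi^M}=\norm{(1-\Pi_M)K\xi^M}=O(1/M).
$$
Using skew-symmetry once more, we see that $(\xi^M)$ is uniformly Cauchy in $\mathcal H$, and by interpolation in every
norm $\norm\cdot_{(p)}$. The limit solves the equation. Solving in both directions of time gives the bijection.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
(i) We use the deformation $Q(t)$ and write $\phi_t$ for its trace.

\emph{The generator.} The selfadjoint polynomials form a real Euclidean space under $\phi_t(xy)$.
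Apply the Gram--Schmidt process to a fixed basis ordered by degree. This gives an orthonormal basis $e_\alpha(t)$, smooth
in $t$, whose elements of degree $\abs\alpha=k$ span $W(F_k)$ over $\mathbb C$. We may assume that the matrices
$(\phi_t(\dot e_\alpha e_\beta))_{\abs\alpha=\abs\beta=k}$ are symmetric. Indeed, if $Z$ is the skew-symmetric part of such a matrix,
it is removed by rotating the basis of degree $k$ with an orthogonal solution of $\dot O=-OZ$.

Let $\mathcal H$ be the real $\ell^2$ space over the indices $\alpha$, and let $U_t\xi=\sum\xi_\alpha e_\alpha(t)$. Define
$$
K_{\beta\alpha}(t)=-\phi_t\bigl(e_\beta\,(\dot e_\alpha+\delta e_\alpha)\bigr).
$$
By Proposition~\ref{prop:field} these numbers are real and continuous in $t$. For finitely supported $\xi$,
\begin{equation}\label{eq:UK}
U_tK\xi=-\dot U_t\xi-\delta U_t\xi .
\end{equation}
Differentiating the orthonormality relations and using \eqref{eq:continuity} shows that $K$ is skew-symmetric.

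The polynomial $\dot e_\alpha$ has degree at most $\abs\alpha$. So for $l>k$ the block $K^{lk}$ is the corresponding block of
$-\delta$, and it is bounded by Proposition~\ref{prop:raising}. The blocks with $l<k$ are bounded by skew-symmetry.
The block $K^{kk}$ is skew-symmetric and differs from the block of $-\delta$ by a symmetric matrix. It is thus the
skew-symmetric part of the latter, and has norm at most $Ck$. Hence Lemma~\ref{lem:evolution} applies.

\emph{Products are preserved.} Corollary~\ref{cor:haagerup} gives $\norm{U_t\xi}\le C\norm\xi_{(2)}$ in operator norm.
Therefore $U_t\SSS\subset A_{Q(t)}$, and the trilinear forms
$$
\tau_t(\xi,\eta,\zeta)=\phi_t(U_t\xi\;U_t\eta\;U_t\zeta)
$$
are bounded on $\SSS$ uniformly in $t$. For fixed finitely supported vectors, \eqref{eq:continuity} and \eqref{eq:UK} give
$$
\dot\tau_t(\xi,\eta,\zeta)=-\tau_t(K\xi,\eta,\zeta)-\tau_t(\xi,K\eta,\zeta)-\tau_t(\xi,\eta,K\zeta).
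$$
Both sides of the integrated form of this identity are continuous on $\SSS$, so it holds for all vectors in $\SSS$.
Consequently $\tau_t(\xi(t),\eta(t),\zeta(t))$ is constant for any three solutions of $\dot\xi=K\xi$.

Let $\SSS_t$ be the complex span of $U_t\SSS$. It contains $\PP$, so it is norm dense in $A_{Q(t)}$.
The rule $U_1\xi(1)\mapsto U_0\xi(0)$ extends to a unitary $\Theta:L^2(\phi_1)\to L^2(\phi_0)$. It maps $\SSS_1$ onto
$\SSS_0$, commutes with the involution, and satisfies
$$
\phi_0(\Theta x\;\Theta y\;\Theta z)=\phi_1(xyz)\qquad(x,y,z\in\SSS_1).
$$
As $z$ ranges over a dense subspace, $\Theta(xy)=\Theta(x)\Theta(y)$ in $L^2(\phi_0)$. Thus conjugation by $\Theta$ takes
left multiplication by $x$ to left multiplication by $\Theta x$. It therefore defines an isomorphism
$A_{Q(1)}\to A_{Q(0)}$, and likewise an isomorphism of the von Neumann algebras.

\emph{The other variables are fixed.} Let $x$ be a selfadjoint polynomial in the $X_j$, $j\ne0$, and write
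$x=U_t\xi(t)$. Since $\delta x=0$, equation \eqref{eq:UK} shows that $\dot\xi=K\xi$. Hence $\Theta x=x$.
In particular $\Theta1=1$, so the isomorphism preserves the trace. For $Q(0)$, a pairing in which a chord of letter $0$
is crossed has weight zero. This means that $X_0$ is standard semicircular and free from the other variables
with respect to $\phi_0$. We take $S=\Theta^{-1}X_0$.

(ii) The estimate in this part is of the kind used in \cite{BCKW}. Let $\mathcal B$ be the von Neumann algebra
generated by the $X_j$, $j\ne0$, and suppose that $\Gamma_Q$ is the free product of $\mathcal B$ with another algebra.
The decomposition into reduced words shows that $L^2(\Gamma_Q)\ominus L^2(\mathcal B)$ is a multiple of the bimodule
$L^2(\mathcal B)\otimes L^2(\mathcal B)$. It contains the unit vector $X_0$. Hence the functional
$x\otimes y\mapsto\phi(X_0xX_0y)$ has norm one for the norm of $\mathcal B\otimes_{\min}\mathcal B^{\mathrm{op}}$.

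Put $\sigma^2=\sum_{j\ne0}q_{0j}^2$. Choose an orthonormal basis $(f_\alpha)$ of the span of the words of length $k$
not containing $0$, with $\Lambda f_\alpha=\lambda_\alpha f_\alpha$. On
$z=\sum\lambda_\alpha W(f_\alpha)\otimes W(f_\alpha)^*$ the functional takes the value $\sum\lambda_\alpha^2=\sigma^{2k}$.
By Corollary~\ref{cor:haagerup}, the norm of $z$ is at most $C(k+1)^2\sigma^k$. Letting $k\to\infty$ gives $\sigma\le1$.
\end{proof}

\begin{Corollary}
Let $X_1,\dots,X_n$ be $q$-Gaussian. If $nq^2<1$, there are free standard semicircular variables $S_1,\dots,S_n$ with
$$
C^*(1,S_1,\dots,S_i)=C^*(1,X_1,\dots,X_i)\qquad(1\le i\le n).
$$
In particular $A_q(n)\cong A_0(n)$ and $\Gamma_q(n)\cong L(\mathbb F_n)$ for $\abs q<1/\sqrt n$.
If $(n-1)q^2>1$, no such variables exist, even if the $C^*$-algebras are replaced by von Neumann algebras.
\end{Corollary}
\begin{proof}
Apply part (i) to the last variable of each family $X_1,\dots,X_i$. Then $S_i$ is free from the algebra generated by its
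predecessors, so the $S_i$ are free. The last assertion is part (ii).
\end{proof}

The same induction applies to mixed parameters and to infinite families.

\begin{Corollary}
Let $(X_i)_{i\ge1}$ be $Q$-Gaussian with $\sup\abs{q_{ij}}<1$. If $\sum_{j\le i}q_{ij}^2<1$ for every $i$, then $A_Q$ is
generated by a free semicircular sequence and $\Gamma_Q\cong L(\mathbb F_\infty)$.
\end{Corollary}

For example, this holds for every $q\in(-1,1)$ if $q_{ij}=q$ for $\abs{i-j}=1$ and $q_{ij}=0$ otherwise.

\section{Exchangeable copies. The theorems of Cram\'er and Marcinkiewicz}

The resemblance to free probability disappears when a variable is considered together with its interchangeable copies.
Let $q$ be constant. The exchangeability system $\EE_q$ for $A_q(n)$, in the sense of \cite{L1}, is obtained from a
$q$-Gaussian family indexed by $I\times\mathbb N$. We write $Z^{(h)}$ for the $h$-th copy of $Z\in A_q(n)$.
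The cumulants are determined by
$$
\phi(Z_1^{(h_1)}\cdots Z_r^{(h_r)})=\sum_{\pi\le\ker h}K_\pi(Z_1,\dots,Z_r).
$$
For $\EE_q$-independent variables all mixed cumulants vanish \cite{L1}. That is, a cumulant whose entries are taken from
these variables is zero if one block contains two different ones.

\begin{Definition}
A selfadjoint $Y$ has \emph{order at most $m$} if $K_\pi(Z_1,\dots,Z_r)=0$ whenever some block of $\pi$ has more than
$m$ elements and all its entries equal $Y$. The entries in the other blocks are arbitrary.
We call $Y$ \emph{Gaussian} if it has order at most $2$.
\end{Definition}

Finite order is the hypothesis of Marcinkiewicz' theorem as formulated in \cite{L2}. Note that we also allow
arbitrary entries in the other blocks in the definition of a Gaussian variable. In free probability, which is the case $q=0$,
both of the following statements fail \cite{BV}.

\begin{Theorem}
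Let $0<\abs q<1$.
\begin{enumerate}
\item[(i)] A selfadjoint $Y\in A_q(n)$ of finite order has the form $a+\sum a_iX_i$. In particular it is Gaussian.
\item[(ii)] If a Gaussian $Y\in A_q(n)$ is a sum of selfadjoint $\EE_q$-independent variables, then every summand is Gaussian.
\end{enumerate}
\end{Theorem}
\begin{proof}
For homogeneous entries, M\"obius inversion of the Wick formula shows that $K_\pi$ is the sum over those pairings whose
chords connect the entries exactly into the blocks of $\pi$. In particular $a+\sum a_iX_i$ is Gaussian.

Let $G$ be a selfadjoint unit vector in $F_1$. To \emph{enclose} some consecutive entries of a cumulant means to insert
$G$ before and after them, and to make these two entries a new block. If $L$ chords leave the enclosed entries, this
multiplies the weight of a pairing by $q^L$. Enclosing a single entry $Z$ is thus equivalent to replacing it by $q^NZ$.
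By continuity this holds for all $Z\in A_q(n)$, since $q^N$ is bounded on this algebra by Corollary~\ref{cor:haagerup}.

(i) Suppose that $Y$ has order at most $m$. Fix $k\ge2$ and let $W(f)$ be the component of $Y$ in $F_k$.
By repeated enclosure, the cumulants in the definition still vanish if each entry of the large block is replaced by
$p(q^N)q^NY$, where $p$ is a polynomial. Let $p$ tend uniformly to the indicator function of $q^k$ on
$\{0,1,q,q^2,\dots\}$. By Corollary~\ref{cor:haagerup} these elements converge in norm to $q^kW(f)$.
Hence $W(f)$ has order at most $m$.

Take a block of $r$ entries $W(f)$, where $r>\max(m,2)$ is even. For $1\le i<r$, enclose the entries $i$ and $i+1$ exactly
$j_i$ times. The crossings among the new chords contribute a nonzero factor which does not depend on the pairing.
Apart from it, the weight of a connected pairing is multiplied by $\prod_iq^{j_i(2k-2k_{i,i+1})}$.
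The sum vanishes for all $j_1,\dots,j_{r-1}$, and the powers of $q$ are distinct. So the sum over the connected pairings
with prescribed numbers $k_{i,i+1}$ vanishes.

Prescribe $k_{i,i+1}=k-1$ for odd $i$ and $k_{i,i+1}=1$ for even $i$. Then the only other band is a single chord from
$1$ to $r$. All such pairings are connected, and no bands interlace. By Lemma~\ref{lem:bands} their sum is
$\tr((V^*V)^{r/2})$, where
$$
V:F_1\to F_{k-1},\qquad Vx=\sum[f_{(2)},x]\,f_{(1)},
$$
is a corner of the selfadjoint operator $W(f)$. Thus $V=0$, that is, $\Delta_{k-1,1}f=0$.
By \eqref{eq:PDelta} we get $f=0$.

(ii) Let $Y=\sum_sY_s$. We may assume that all these variables are centered. The variances add, so we may also assume $Y\ne0$.
By (i) we can use a multiple of $Y$ as $G$. Enclose the first entry of $K_2(Y_s,Y_{s'})$ exactly $j$ times, where $s\ne s'$.
By multilinearity the result is a sum of mixed cumulants. Hence $\phi\bigl((q^{jN}Y_s)Y_{s'}\bigr)=0$ for all $j$.
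It follows that for each $k$ the components of the $Y_s$ in $F_k$ are mutually orthogonal.
For $k\ge2$ their sum is zero, so each of them is zero.
\end{proof}

We have not settled whether $\Gamma_q(n)$ is a free group factor when $nq^2\ge1$. By Theorem~\ref{thm:main}(ii),
if $(n-1)q^2>1$, an isomorphism cannot take the algebra of $n-1$ of the generators to a free factor.

\end{document}
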